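\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathrsfs,enumerate}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\Lip}{Lip}
\newcommand{\ess}{\widehat{\mu}_{\mathrm{ess}}}
\newcommand{\abso}{\widehat{\mu}_{\mathrm{abs}}}
\newcommand{\ddc}{\mathrm{dd^c}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}

\title{Equidistribution and sphere packings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every relatively ample line bundle on an arithmetic surface carries real-analytic metrics of strictly positive curvature for which the essential minimum equals the normalized height. The hypotheses of the equidistribution theorem of Szpiro, Ullmo and Zhang can therefore be met on every curve. The proof combines the arithmetic Hodge index theorem with Levenshtein's bound for sphere packings in large dimension.
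\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An equidistribution theorem for points of small height says something only when such points exist. The theorem of Szpiro, Ullmo and Zhang \cite{SUZ} is stated for an arbitrary arithmetic variety with a smooth metric of strictly positive curvature. It assumes the existence of small points, and in its applications they come from an abelian variety. This article studies how restrictive that assumption is.

Let $X$ be a smooth, projective and geometrically connected curve over a number field $K$. Let $\overline L$ be a semipositive Hermitian line bundle on a model of $X$, of degree $D>0$ on $X$. It defines a height $h_{\overline L}$ on the closed points of $X$. Write $\abso(\overline L)$ for the infimum of this function, $\ess(\overline L)$ for its essential minimum, and $h_{\overline L}(X)$ for the normalized height of $X$. Zhang's theorem on successive minima \cite[Theorem 1.10]{Zhang95} reads
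\begin{equation}\label{Equ:Zhang}
\ess(\overline L)\geqslant h_{\overline L}(X)\geqslant\tfrac12\big(\ess(\overline L)+\abso(\overline L)\big).
\end{equation}
The variational principle of \cite{SUZ}, extended to semipositive metrics in \cite{Autissier,Yuan}, applies to sequences of distinct points whose heights tend to $h_{\overline L}(X)$. Such a sequence exists exactly when
\begin{equation}\label{Equ:E}
\ess(\overline L)=h_{\overline L}(X).
\end{equation}

Chen \cite{Chen} interpreted the variational principle as a differentiability property. He pointed out that \eqref{Equ:E} appears to be very strong, since it forces the asymptotic measure of $\overline L$ to be a Dirac mass. It already fails for the Fubini--Study metric on $\mathbb P^1_{\mathbb Z}$, where the two sides are $\frac12\log2$ and $\frac14$. Later work, such as \cite{BPRS,BS}, has sought to do without it.

The known instances of \eqref{Equ:E} come from special constructions. They include N\'eron--Tate and dynamical heights \cite{Zhang95}, heights attached to sets of capacity one \cite{Rumely}, and heights attached to sections of elliptic surfaces \cite{DM}. Recently Kawaguchi and Pazuki \cite{KP} used an infinite composition of rational maps to obtain a continuous semipositive metric on $\mathbb P^1$ which satisfies \eqref{Equ:E} and whose minimum height is not attained. These constructions generally give singular or degenerate curvature. For example, the equilibrium measure of a rational map is absolutely continuous only for Latt\`es maps \cite{Zdunik}, and its density is then unbounded. To our knowledge, the only examples on curves with smooth and strictly positive curvature were the N\'eron--Tate heights in genus one. One might expect a rigidity theorem saying that there are no others. We prove the opposite (Theorem \ref{Thm:main}):
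\begin{quote}\it
On any arithmetic surface, any relatively ample line bundle admits real-analytic Hermitian metrics of strictly positive curvature such that
\[h_{\overline L}(x)>h_{\overline L}(X)=\ess(\overline L)\quad\text{for every closed point }x\text{ of }X.\]
These metrics may be prescribed at all archimedean places but one.
\end{quote}
This applies to $\mathcal O(1)$ on $\mathbb P^1_{\mathbb Z}$ as well as to curves of genus at least two. The analytic solutions of \eqref{Equ:E} are moreover uniformly dense among the continuous semipositive solutions. They also give, on every arithmetic surface, an analogue of Mumford's example of a strictly nef line bundle which is not ample.

The metrics are found by a probabilistic argument. Equip the space of metrics at one place with the Dirichlet norm. For each closed point $x$, the condition $h_{\overline L}(x)<h_{\overline L}(X)$ cuts out a Euclidean ball in every finite-dimensional affine subspace, and we must find a metric outside all these balls. Two distinct points have nonnegative intersection at the finite places. By the Hodge index theorem, it follows that two of the balls, of the same radius $r$, have centres at distance at least $\sqrt2\,r$, up to a correction term. Without the correction, their density in dimension $k$ would be at most $2^{k/2}$ times the best density of a sphere packing. Levenshtein \cite{Levenshtein} bounded the latter by $(e/4+o(1))^k$, and the product is exponentially small because $e^2<8$. The correction can be much larger than $r^2$, but it is a positive semidefinite kernel, and the linear programming proof of Levenshtein's bound absorbs it. Hence the balls of radius $r$ can be avoided by using a number of eigenfunctions of the Laplacian which is only a power of $\log(1/r)$. This is why the resulting metric is analytic.

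Several ingredients are borrowed. The expression of heights as energies and its regularization follow Favre and Rivera-Letelier \cite{FRL}, and the use of the heat kernel for this purpose is due to Elkies \cite[Chapter VI, \S5]{Lang}. The Poisson summation argument is that of Cohn and Elkies \cite{CE}, applied to a variant of Levenshtein's auxiliary function.

Section \ref{Sec:reminders} collects the facts we need about metrics. Section \ref{Sec:criterion}, which involves no arithmetic, gives a criterion for a family of balls not to cover a Hilbert cube. Section \ref{Sec:bounds} contains the two lower bounds for heights that the criterion requires. In Section \ref{Sec:applications} we prove the theorem and draw its consequences.

\section{Reminders on Hermitian line bundles}\label{Sec:reminders}

Throughout, $\mathscr X$ is an integral scheme, projective and flat over $\mathcal O_K$, whose generic fibre $X$ is a smooth geometrically connected curve. Passing to a desingularization changes no height, so we assume that $\mathscr X$ is regular. We fix a line bundle $L$ on $\mathscr X$ which has degree $D>0$ on $X$ and nonnegative degree on each vertical curve.

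\subsection{Metrics and heights}

For an archimedean place $w$ of $K$, let $X_w$ be the associated compact Riemann surface and put $n_w=[K_w:\mathbb R]/[K:\mathbb Q]$. If $w$ is real, an object on $X_w$ is called \emph{symmetric} when it is invariant under complex conjugation. If $w$ is complex, this word imposes no condition. A Hermitian line bundle $\overline L$ consists of $L$ and a symmetric continuous metric on each $X_w$. A metric is \emph{semipositive} if its curvature current is nonnegative. It is \emph{positive} if it is smooth and its curvature form is strictly positive everywhere. We take $\ddc=\frac i\pi\partial\overline\partial$, so that $\ddc\log|z|=\delta_0$.

All arithmetic degrees and intersection numbers are divided by $[K:\mathbb Q]$. For a closed point $x$ of $X$, with Zariski closure $\overline{\{x\}}$ in $\mathscr X$, we set
\[h_{\overline L}(x)=\frac{\widehat{\deg}\big(\overline L|_{\overline{\{x\}}}\big)}{[K(x):K]},\qquad h_{\overline L}(X)=\frac{\overline L\cdot\overline L}{2D}.\]
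We denote by $\eta_{x,w}$ the uniform probability measure on the points of $X_w$ above $x$.

Until the end of Section \ref{Sec:bounds} we fix an archimedean place $v$. We assume that all the metrics of $\overline L$ are positive and that the metric at $v$ is real-analytic. Put $\mu_w=c_1(\overline L)_w/D$, and abbreviate $\mu=\mu_v$ and $\eta_x=\eta_{x,v}$. Let $\mathcal D_w$ be the space of real Lipschitz functions on $X_w$ modulo constants, with the Dirichlet scalar product
\[\langle\varphi,\psi\rangle=\frac1{2\pi}\int_{X_w}\nabla\varphi\cdot\nabla\psi.\]
This equals $-\int\varphi\,\ddc\psi$ when $\psi$ is smooth. The associated norm is written $\|\cdot\|$. For $\varphi\in\mathcal D_v$, define
\begin{equation}\label{Equ:H}
H_\varphi(x)=\frac{h_{\overline L}(x)-h_{\overline L}(X)}{n_vD}+\int\varphi\dd(\eta_x-\mu)+\frac12\|\varphi\|^2.
\end{equation}

Suppose that $\varphi$ is smooth and symmetric, and let $\overline L(\varphi)$ be obtained by multiplying the metric at $v$ by $e^{-D\varphi}$. Its curvature at $v$ is $D(\mu+\ddc\varphi)$. The height of $x$ increases by $n_vD\int\varphi\dd\eta_x$, and the self-intersection increases by $n_vD^2(2\int\varphi\dd\mu-\|\varphi\|^2)$. Therefore
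\begin{equation}\label{Equ:meaning}
h_{\overline L(\varphi)}(x)-h_{\overline L(\varphi)}(X)=n_vD\,H_\varphi(x).
\end{equation}

\subsection{The heat kernel}\label{SubSec:heat}

Give $X_w$ the conformal metric with area form $\mu_w$. Put $\Delta\varphi=\ddc\varphi/\mu_w$ and $P_\tau=e^{\tau\Delta}$. We use the following standard facts, in which $C$ is a constant.

The kernel $p_\tau(z,z')$ of $P_\tau$ is positive. It is at most $C/\tau$ for $\tau\leqslant1$, and it tends to $1$ exponentially fast as $\tau\to\infty$. The Green function
\[g_w(z,z')=\int_0^\infty\big(p_s(z,z')-1\big)\dd s\]
satisfies $\ddc g_w(\cdot,z')=\mu_w-\delta_{z'}$ and $\int g_w(\cdot,z')\dd\mu_w=0$. On $\mathcal D_v$, the quantity
\[\Lambda(\varphi)=\sup_{0<\tau\leqslant1}\tau^{-1/2}\|P_\tau\varphi-\varphi\|_{\sup}\]
is subadditive and satisfies $\Lambda(P_s\varphi)\leqslant\Lambda(\varphi)\leqslant C\Lip(\varphi)$ for all $s>0$.

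Let $(e_j)_{j\geqslant1}$ be a complete system of nonconstant symmetric eigenfunctions of $-\Delta$ on $X_v$, orthonormal in $\mathcal D_v$ and ordered by increasing eigenvalues $\lambda_j$. The min-max principle, applied to symmetric bump functions with disjoint supports, gives $\lambda_j\leqslant Cj$. Elliptic estimates then give $\|e_j\|_{C^2}\leqslant Cj^C$. By \cite{Seeley}, a series $\sum t_je_j$ is real-analytic as soon as $\sum t_j^2\exp(c\sqrt{\lambda_j})<\infty$ for some $c>0$. In particular, $P_s\varphi$ is real-analytic for $s>0$ and symmetric $\varphi$.

\section{A non-covering criterion by linear programming}\label{Sec:criterion}

This section is independent of the preceding one. All pre-Hilbert spaces are real.

\subsection{Balls with small overlaps}

A Schwartz function on $\mathbb R^k$ is \emph{of positive type} if its Fourier transform is nonnegative. A product of two such functions is again of positive type. We denote by $\mathbb B_k$ the unit ball of $\mathbb R^k$.

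\begin{lemm}\label{Lem:auxiliary}
For every sufficiently large $k$, there is a nonzero Schwartz function $f\geqslant0$ on $\mathbb R^k$ such that $f(a)$ and $(1.96-|a|^2)f(a)$ are of positive type and
\[f(0)\vol(\mathbb B_k)\leqslant(0.36\,e)^k\int_{\mathbb R^k}f.\]
\end{lemm}

\begin{proof}
In this proof $\Delta$ is the Euclidean Laplacian. Let $p=\lceil\sqrt k\rceil\geqslant3$. The function $\psi_0(\omega)=\max(1-|\omega|^2,0)^p$ is of class $C^2$. For $|\omega|<1$ and $y=(1-|\omega|^2)^{-1}$, we have
\[-\frac{\Delta\psi_0}{\psi_0}=2p(k+2p-2)y-4p(p-1)y^2\leqslant\lambda:=\frac{p(k+2p-2)^2}{4(p-1)}.\]
As $k\to\infty$, we have $\sqrt\lambda/1.4\sim k/2.8$, and $1/2.8<0.36$. Dilate $\psi_0$ by the factor $\sqrt\lambda/1.4$, and convolve with an even nonnegative mollifier of small support. For large $k$ we obtain a nonzero smooth even function $\psi\geqslant0$, supported in the ball of radius $0.36k$, such that $\Delta\psi+1.96\,\psi\geqslant0$.

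The function $F(a)=\int\psi(\omega)e^{ia\cdot\omega}\dd\omega$ is real, and both $F$ and $(1.96-|a|^2)F$ are of positive type. So $f=F^2$ has the required positivity properties. The Cauchy--Schwarz inequality and Plancherel's formula give
\[f(0)\leqslant(0.36k)^k\vol(\mathbb B_k)\int\psi^2=\Big(\frac{0.36k}{2\pi}\Big)^k\vol(\mathbb B_k)\int f.\]
We conclude by the inequality $\vol(\mathbb B_k)^2\leqslant(2\pi e/k)^k$.
\end{proof}

\begin{prop}\label{Pro:packing}
Let $k$ be as in Lemma \ref{Lem:auxiliary}, let $\rho>0$ and $M\geqslant0$, and let $\Pi=\prod_{j=1}^k[-\ell_j,\ell_j]$ with all $\ell_j\geqslant10^3\rho$. Let $(B_x)_{x\in I}$ be a family of balls meeting $\Pi$, with centres $a_x$ and radii in $[\rho,1.01\rho]$. Assume that there are vectors $c_x$ in a pre-Hilbert space such that $\|c_x\|^2\leqslant M\rho^2$ and
\begin{equation}\label{Equ:overlap}
|a_x-a_y|^2\geqslant1.98\rho^2+2\langle c_x,c_y\rangle\qquad(x\neq y).
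\end{equation}
Then $\sum_{x\in I}\vol(B_x)\leqslant100(1+M)(0.992)^k\vol(\Pi)$.
\end{prop}

\begin{proof}
We may assume that $\rho=1$ and that $I$ has finite cardinality $q$. Let $f$ be given by Lemma \ref{Lem:auxiliary}, and put $f_1(a)=(1.98-|a|^2)f(a)$. Then $f_1$ is of positive type and $\int f_1\geqslant0.02\int f$. We estimate $S=\sum_{x,y}f_1(a_x-a_y)$ in two ways.

The matrices $(f(a_x-a_y))$ and $(\langle c_x,c_y\rangle)$ are positive semidefinite, so $\sum_{x,y}\langle c_x,c_y\rangle f(a_x-a_y)\geqslant0$. Since $f\geqslant0$, the hypothesis \eqref{Equ:overlap} gives
\[S\leqslant1.98\,qf(0)-2\sum_{x\neq y}\langle c_x,c_y\rangle f(a_x-a_y)\leqslant2(1+M)qf(0).\]

Let $\Gamma$ be the lattice $\prod_j(2\ell_j+6)\mathbb Z$. The $j$-th coordinate of $a_x$ has absolute value at most $\ell_j+2$. Hence $|a_x-a_y+\gamma|\geqslant2$, and so $f_1(a_x-a_y+\gamma)\leqslant0$, for every nonzero $\gamma\in\Gamma$. By Poisson summation, keeping only the term of frequency zero,
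\[S\geqslant\sum_{\gamma\in\Gamma}\sum_{x,y}f_1(a_x-a_y+\gamma)\geqslant\frac{q^2\int f_1}{\covol(\Gamma)}\geqslant\frac{0.02\,q^2\int f}{(1.003)^k\vol(\Pi)}.\]
Comparing the two estimates, we obtain
\[q\,(1.01)^k\vol(\mathbb B_k)\leqslant100(1+M)\,(1.01\cdot1.003\cdot0.36\,e)^k\vol(\Pi).\]
Finally, $1.01\cdot1.003\cdot0.36\,e<0.992$.
\end{proof}

\subsection{Non-covering criterion}\label{SubSec:cube}

Fix $\sigma>0$, and put
\[\sigma_j=\sigma\exp(-j^{2/3}),\qquad Q=\prod_{j\geqslant1}[-\sigma_j,\sigma_j].\]
Let $\mathbf P$ be the product of the uniform probability measures on the factors of $Q$. We consider a countable family of functions on $2Q$ of the form
\[\Phi_x(t)=\alpha_x-\sum_ja_{x,j}t_j+\frac12\sum_jt_j^2\qquad(x\in I),\]
where $\sum_j\sigma_j|a_{x,j}|<\infty$. We write $\nabla_k\Phi_x(t)=(t_j-a_{x,j})_{1\leqslant j\leqslant k}$.

\begin{theo}\label{Thm:criterion}
Let $k_0$ be sufficiently large in terms of $\sigma$ alone. Assume the following two conditions.
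\begin{enumerate}[1)]
\item One has $\Phi_x(t)\geqslant-\sigma_{k_0}^3$ for all $x\in I$ and $t\in2Q$.
\item For all $k\geqslant k_0$ and $t\in2Q$, there are vectors $(c_x)_{x\in I}$ in a pre-Hilbert space such that $\|c_x\|^2\leqslant\sigma_k^{-7}$ and, for $x\neq y$,
\[\Phi_x(t)+\Phi_y(t)\geqslant\nabla_k\Phi_x(t)\cdot\nabla_k\Phi_y(t)+\langle c_x,c_y\rangle-\sigma_k^3.\]
\end{enumerate}
Then the set of $t\in Q$ such that $\Phi_x(t)>0$ for every $x\in I$ has probability at least $1/2$.
\end{theo}

\begin{proof}
We may assume $\sigma_{k_0}\leqslant10^{-10}$. Each set $\{\Phi_x=0\}$ is negligible, so it is enough to prove $\sum_x\mathbf P(\Phi_x<0)\leqslant1/2$.

The quantity $|\nabla_k\Phi_x(t)|^2-2\Phi_x(t)$ depends only on the coordinates $t_j$ with $j>k$. When it is positive, we denote its square root by $R_{x,k}(t)$. With those coordinates fixed, the inequality $\Phi_x<0$ defines in $\mathbb R^k$ the ball of centre $a_x=(a_{x,j})_{j\leqslant k}$ and radius $R_{x,k}$. Wherever $\Phi_x<0$, all the $R_{x,k}$ are defined, and
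\begin{equation}\label{Equ:radii}
R_{x,k}^2=R_{x,k-1}^2+(t_k-a_{x,k})^2.
\end{equation}
Put $\rho_k=10^{-4}\sigma_k$ and
\[E_{x,k}=\{t\in2Q\mid\Phi_x(t)<0,\ \rho_k\leqslant R_{x,k}(t)\leqslant10\rho_k\}.\]

\emph{Step 1: the sets $E_{x,k}$ are small.} Fix $k\geqslant k_0$ and coordinates $t_j\in[-2\sigma_j,2\sigma_j]$ for $j>k$. Condition 2), applied at any point of this slice, can be rewritten as
\[|a_x-a_y|^2\geqslant R_{x,k}^2+R_{y,k}^2+2\langle c_x,c_y\rangle-2\sigma_k^3.\]
Note that $2\sigma_k^3\leqslant0.02\rho_k^2$. The interval $[\rho_k,10\rho_k]$ is covered by $232$ intervals $[\rho,1.01\rho]$ with $\rho_k\leqslant\rho\leqslant10\rho_k$. For each of them, Proposition \ref{Pro:packing} applies with $\Pi=\prod_{j\leqslant k}[-\sigma_j,\sigma_j]$ and $M=10^8\sigma_k^{-9}$. So the volumes of the slices of the sets $E_{x,k}$, summed over $x$, are at most $\theta_k\vol(\Pi)$, where
\[\theta_k=23200\,(1+10^8\sigma_k^{-9})(0.992)^k.\]
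In particular $\sum_x\mathbf P(E_{x,k}\cap Q)\leqslant\theta_k$. The series $\sum\theta_k$ converges.

\emph{Step 2: decomposition of $\{\Phi_x<0\}$.} Let $t\in Q$ satisfy $\Phi_x(t)<0$. We claim that $R_{x,k_0}(t)\leqslant10\rho_{k_0}$. If not, move $(t_1,\dots,t_{k_0})$ towards the centre of the ball by the distance $10\rho_{k_0}$, stopping at the centre if it is reached. The new point lies in $2Q$, and there $2\Phi_x\leqslant-(10\rho_{k_0})^2=-10^{-6}\sigma_{k_0}^2$. This contradicts condition 1).

By \eqref{Equ:radii}, there is a least $k\geqslant k_0$ such that $R_{x,k}(t)\geqslant\rho_k$. Then either $t\in E_{x,k}$, or $k>k_0$ and $t$ belongs to
\[J_{x,k}=\{t\in Q\mid\Phi_x(t)<0,\ R_{x,k-1}(t)<\rho_{k-1},\ R_{x,k}(t)>10\rho_k\}.\]

\emph{Step 3: the sets $J_{x,k}$ are small.} Since $10\rho_k>3\rho_{k-1}$, the identity \eqref{Equ:radii} shows that $|t_k-a_{x,k}|>\rho_{k-1}$ on $J_{x,k}$. For $t\in J_{x,k}$, define $t'$ by changing only the $k$-th coordinate, according to
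\[t_k'-a_{x,k}=\operatorname{sgn}(t_k-a_{x,k})\sqrt{(t_k-a_{x,k})^2-\rho_{k-1}^2}.\]
This lowers $2\Phi_x$ by $\rho_{k-1}^2$ and raises $R_{x,k-1}^2$ by the same amount. Moreover $|t_k'-t_k|\leqslant\rho_{k-1}\leqslant\sigma_k$. Hence $t'\in E_{x,k-1}$.

The map $t_k\mapsto t_k'$ is injective and has derivative at least $1$. It follows that $\mathbf P(J_{x,k})\leqslant\mathbf P'(E_{x,k-1})$, where $\mathbf P'$ is obtained from $\mathbf P$ by replacing the $k$-th factor by the measure $\mathrm dt_k/(2\sigma_k)$ on $[-2\sigma_k,2\sigma_k]$. This factor has mass $2$, so the estimate on slices in Step 1 gives $\sum_x\mathbf P(J_{x,k})\leqslant2\theta_{k-1}$.

Altogether $\sum_x\mathbf P(\Phi_x<0)\leqslant3\sum_{k\geqslant k_0}\theta_k$, which is at most $1/2$ for large $k_0$.
\end{proof}

\section{Lower bounds for heights}\label{Sec:bounds}

We return to the setting of Section \ref{Sec:reminders}. The two subsections below will supply conditions 2) and 1) of Theorem \ref{Thm:criterion}, in that order.

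\subsection{Pairs of points}

We use the Hodge index theorem of Faltings and Hriljac \cite{Faltings,Hriljac} in the following form. Let $\overline M$ be a Hermitian $\mathbb Q$-line bundle on $\mathscr X$, with zero curvature and of degree zero on $X$. There is a vertical $\mathbb Q$-divisor $V$, supported on the reducible fibres, which has the same intersection number as $\overline M$ with every vertical curve. One has
\begin{equation}\label{Equ:Hodge}
-\overline M\cdot\overline M=\widehat h(M_K)-V\cdot V,\qquad V\cdot V\leqslant0,
\end{equation}
where $\widehat h$ is the suitably normalized N\'eron--Tate height on the Jacobian of $X$. So the opposite of the intersection pairing is positive semidefinite on these bundles. Extending scalars to $\mathbb R$ and dividing by the kernel, we obtain a pre-Hilbert space $\mathcal E_0$.

\begin{prop}\label{Pro:pairs}
For each $A>0$ there is a constant $C\geqslant1$ with the following property. For every $\tau\in(0,\frac12]$, there are a pre-Hilbert space $\mathcal E$ containing $\mathcal D_v$ isometrically and vectors $b_x\in\mathcal E$, indexed by the closed points of $X$, such that:
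\begin{enumerate}[1)]
\item $\|b_x\|^2\leqslant C\log(1/\tau)$ whenever $H_0(x)\leqslant A$;
\item $\langle b_x,\varphi\rangle=\int P_\tau\varphi\dd(\eta_x-\mu)$ for all $\varphi\in\mathcal D_v$;
\item for all $\varphi\in\mathcal D_v$ and $x\neq y$,
\[H_\varphi(x)+H_\varphi(y)\geqslant\langle b_x+\varphi,b_y+\varphi\rangle-C(1+\Lambda(\varphi))\sqrt\tau.\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $\overline N_x$ be the arithmetic $\mathbb Q$-divisor $\overline{\{x\}}/[K(x):K]$ with the Green functions $\int g_w(\cdot,z')\dd\eta_{x,w}(z')$. Its curvature at $w$ is $\mu_w$. Since $g_w$ has mean zero and the intersections at the finite places are nonnegative,
\[\overline N_x\cdot\overline L=h_{\overline L}(x),\qquad\overline N_x\cdot\overline N_y\geqslant\sum_wn_w\iint g_w\dd\eta_{x,w}\dd\eta_{y,w}\quad(x\neq y).\]
Put $\overline M_x=\overline N_x-\overline L/D$, which defines an element of $\mathcal E_0$. Expanding $\overline M_x\cdot\overline M_y$ gives
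\begin{equation}\label{Equ:pair}
n_v\big(H_0(x)+H_0(y)\big)=\overline N_x\cdot\overline N_y-\overline M_x\cdot\overline M_y.
\end{equation}

Consider the smooth function
\[\beta_{x,w}(z)=\int_\tau^\infty\!\!\int\big(p_s(z,z')-1\big)\dd\eta_{x,w}(z')\dd s\]
on $X_w$. We have $-\Delta\beta_{x,w}=\int p_\tau(\cdot,z')\dd\eta_{x,w}(z')-1$. Therefore $\langle\beta_{x,w},\varphi\rangle=\int P_\tau\varphi\dd(\eta_{x,w}-\mu_w)$ for $\varphi\in\mathcal D_w$, and in particular
\[\langle\beta_{x,w},\beta_{y,w}\rangle=\iint\int_{2\tau}^\infty(p_s-1)\dd s\dd\eta_{x,w}\dd\eta_{y,w}.\]
For $x=y$ this is $O(\log(1/\tau))$. For $x\neq y$ it is at most $\iint g_w\dd\eta_{x,w}\dd\eta_{y,w}+2\tau$, because $p_s\geqslant0$.

Let $\mathcal E$ be the orthogonal sum of $\mathcal E_0$ and the $\mathcal D_w$, and set
\[b_x=\Big(n_v^{-1/2}\,\overline M_x,\ \big((n_w/n_v)^{1/2}\beta_{x,w}\big)_w\Big).\]
Then 2) holds. By \eqref{Equ:pair}, we have $H_0(x)+H_0(y)\geqslant\langle b_x,b_y\rangle-2\tau/n_v$ for $x\neq y$. Together with \eqref{Equ:H}, assertion 2) and the definition of $\Lambda$, this gives 3).

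For 1), it remains to bound $-\overline M_x\cdot\overline M_x$ when $H_0(x)\leqslant A$. We use \eqref{Equ:Hodge}. The class of $M_x$ on $X$ is the mean of the Galois conjugates of $[\widetilde x]-L/D$, where $\widetilde x$ is a geometric point above $x$. By convexity of $\widehat h$ and ampleness of $L$ on $X$, its N\'eron--Tate height is $O(1+|h_{\overline L}(x)|)$, hence bounded. The intersection number of $\overline N_x$ with a component of a fibre lies between $0$ and its intersection number with the whole fibre, which is independent of $x$. There are finitely many reducible fibres, so the term $V\cdot V$ is bounded as well.
\end{proof}

\begin{coro}\label{Cor:count}
Let $A>0$ and $0<\eps\leqslant\frac12$. If $\|\varphi\|_{\sup}+\|\varphi\|\leqslant A$, the number of closed points $x$ with $H_\varphi(x)\leqslant-\eps$ is at most $C'\eps^{-1}\log\big((1+\Lambda(\varphi))/\eps\big)$, where $C'$ is independent of $\varphi$ and $\eps$.
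\end{coro}

\begin{proof}
These points satisfy $H_0(x)\leqslant2A$. Apply Proposition \ref{Pro:pairs} with $\tau$ such that $C(1+\Lambda(\varphi))\sqrt\tau=\eps$. The corresponding vectors $b_x+\varphi$ have mutual scalar products at most $-\eps$, and their squared norms are bounded by some $M=O(\log(1/\tau))$. Expanding the squared norm of a sum of $q$ of them gives $0\leqslant qM-q(q-1)\eps$. Thus $q\leqslant1+M/\eps$.
\end{proof}

\subsection{A uniform lower bound on a cube}\label{SubSec:wells}

Fix $\kappa\in(0,1]$. With the notation of \S\ref{SubSec:heat} and \S\ref{SubSec:cube}, put
\[\varphi_t=\sum_{j\geqslant1}t_je_j\qquad(t\in2Q).\]
These functions are symmetric, of mean zero and bounded in $C^2$. They are real-analytic because $\sqrt{\lambda_j}=O(j^{1/2})$. We fix $\sigma$ so small that
\begin{equation}\label{Equ:small}
\|\varphi_t\|_{\sup}\leqslant\kappa,\qquad|\ddc\varphi_t|\leqslant\mu/4\qquad(t\in2Q).
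\end{equation}
Put $\delta=-\inf_xH_0(x)$. This number is finite because $L$ is ample on $X$, and nonnegative by \eqref{Equ:Zhang}. From now on, $C$ and the implied constants depend only on $\overline L$, $v$, $\kappa$ and $\sigma$.

To raise all the $H_{\varphi_t}(x)$ almost to zero, we subtract from $\varphi_t$ a function with many narrow logarithmic peaks. Its energy increases \eqref{Equ:H} for every $x$, while the linear term only affects points with conjugates in the peaks. The peaks are built by stages, and at each stage they are steered away from the points whose height is already too small.

\begin{prop}\label{Pro:uniform}
For every sufficiently small $\eps>0$, there is a symmetric real-analytic function $u$ on $X_v$ such that
\[0\leqslant u\leqslant8\delta+9\kappa,\qquad\ddc u\leqslant\mu/2,\qquad\|u\|\leqslant C,\qquad\Lambda(u)\leqslant\exp(C\eps^{-2}),\]
and $H_{\varphi_t-u}(x)\geqslant-10\eps$ for all $t\in2Q$ and all closed points $x$.
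\end{prop}

\begin{proof}
\emph{Step 1: the peaks.} Fix finitely many disjoint open subsets of $X_v$, each relatively compact in a holomorphic chart, whose union $U$ satisfies $\mu(U)\geqslant0.99$. When $v$ is real, the real locus is negligible, so we may require that complex conjugation exchange these sets, and their coordinates, in pairs. All the choices below are then made symmetrically.

In each chart take a square grid of mesh $2.2\,\eps$, and let $(S_i)$ be the squares contained in the corresponding open sets. Let $\vartheta$ be the density of $\mu$ with respect to Lebesgue measure in the charts. Put
\[m_i=\frac\pi2\,\eps^2\min_{S_i}\vartheta,\qquad m=\sum_im_i,\qquad N=\big\lceil8(\delta+\kappa)/\eps\big\rceil.\]
Then $C^{-1}\eps^2\leqslant m_i\leqslant C\eps^2$. As $\eps\to0$, the sum $m$ tends to $\pi\mu(U)/9.68$. So for small $\eps$ we have $\frac14\leqslant m\leqslant1$ and $N\eps\leqslant8\delta+9\kappa$.

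Let $G(r)=-\log r-(1-r^2)/2$ for $r\leqslant1$ and $G(r)=0$ for $r\geqslant1$. The current $\ddc G(|z|/\eps)$ is the uniform probability measure on the disc $B(0,\eps)$, minus $\delta_0$. A \emph{configuration} is a family $\xi=(\xi_i)$ in which $\xi_i$ is within $\eps/10$ of the centre of $S_i$. For $0\leqslant n\leqslant N$, define
\[W_{n,\xi}(z)=\min\big\{n\eps,\ m_iG(|z-\xi_i|/\eps)\big\}\quad(z\in S_i),\]
and extend this function by zero. Put $r_{n,i}=\eps\exp(-n\eps/m_i)$. The truncation in $S_i$ takes place at a radius between $e^{-1/2}r_{n,i}$ and $r_{n,i}$. For small $\eps$ we obtain the following properties.
\begin{enumerate}[(a)]
\item One has $\ddc W_{n,\xi}\leqslant\mu/2$, since this inequality holds before truncation and is preserved by taking the minimum with a constant.
\item On $S_i$ one has $|\nabla W_{n,\xi}|\leqslant2m_i/r_{n,i}$. Hence $\Lambda(W_{n,\xi})\leqslant\exp(C\eps^{-2})$. Also $|W_{n,\xi}-W_{n,\xi'}|\leqslant\eps$ if $|\xi_i-\xi_i'|\leqslant r_{n,i}$ for all $i$.
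\item One has $0\leqslant W_{n+1,\xi}-W_{n,\xi}\leqslant\eps$, and $W_{N,\xi}=W_{n,\xi}$ outside $\bigcup_iB(\xi_i,r_{n,i})$.
\item One has $\int W_{n,\xi}\dd\mu=O(\eps^2)$ and $\|W_{n,\xi}\|^2=mn\eps+O(\eps^2)$.
\end{enumerate}
To check the last equality, let $s$ satisfy $m_iG(s)=n\eps$. The contribution of $S_i$ is then
\[m_i^2\int_s^1G'(r)^2r\dd r=m_i^2\Big(G(s)-\int_s^1r(1-r^2)\dd r\Big)=m_in\eps+O(m_i^2).\]

By (d) and \eqref{Equ:small}, we also have $\langle\varphi_t,W_{n,\xi}\rangle=O(\eps^2)$. Therefore
\[F_{n,\xi}(x,t):=H_{\varphi_t}(x)-\int W_{n,\xi}\dd\eta_x+\frac{mn\eps}2\]
differs from $H_{\varphi_t-W_{n,\xi}}(x)$ by at most $\eps$.

\emph{Step 2: few points have to be avoided.} Let $Z_{n,\xi}$ be the set of closed points $x$ such that $F_{n,\xi}(x,t)\leqslant-3\eps$ for some $t\in2Q$. We have
\[|H_{\varphi_t}(x)-H_{\varphi_{t'}}(x)|\leqslant C\sum_jj^C|t_j-t_j'|.\]
Replace by zero the coordinates of $t$ of index greater than $(2\log(1/\eps))^{3/2}$, and round the others towards zero to multiples of $\eps^2$. For small $\eps$, this changes $H_{\varphi_t}(x)$ by at most $\eps$, and leaves at most $\exp(\log^3(1/\eps))$ possible points $t'\in2Q$. Each $x\in Z_{n,\xi}$ satisfies $H_{\varphi_{t'}-W_{n,\xi}}(x)\leqslant-\eps$ for one of them. Corollary \ref{Cor:count}, with (b) and (d), gives
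\begin{equation}\label{Equ:Z}
\#Z_{n,\xi}\leqslant C\eps^{-3}\exp\big(\log^3(1/\eps)\big).
\end{equation}

\emph{Step 3: choice of the configuration.} Let $\xi^0$ consist of the centres of the squares, and suppose that $\xi^n$ has been chosen for some $n<N$. We have $r_{n,i}/r_{n+1,i}\geqslant\exp(1/(C\eps))$, which is much larger than the bound \eqref{Equ:Z}. So, for small $\eps$, there is an integer $q>\eps^{-2}\#Z_{n,\xi^n}$ such that each disc $B(\xi_i^n,r_{n,i}/20)$ contains $q$ disjoint discs of radius $2r_{n+1,i}$.

Number these discs from $1$ to $q$. For each number, form the union over $i$ of the discs bearing it. These $q$ unions are disjoint, so one of them, say $\Omega_n$, satisfies
\begin{equation}\label{Equ:Omega}
\sum_{x\in Z_{n,\xi^n}}\eta_x(\Omega_n)\leqslant\eps^2.
\end{equation}
Let $\xi^{n+1}$ consist of the centres of the discs of $\Omega_n$. Summing the displacements gives $|\xi_i^l-\xi_i^n|\leqslant r_{n,i}/10$ for $l\geqslant n$. In particular, all the $\xi^l$ are configurations. For $\xi=\xi^N$ we have $B(\xi_i,r_{n+1,i})\subset\Omega_n$ for all $i$ and all $n<N$.

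\emph{Step 4: the lower bound.} Fix $x$ and $t$, and write $F_n=F_{n,\xi}(x,t)$. We claim that $F_N\geqslant-7\eps$. By (c), $F_{n+1}\geqslant F_n-\eps$, so the claim holds if $F_n>-4\eps$ for every $n<N$.

Otherwise, let $n<N$ be the first index with $F_n\leqslant-4\eps$. By (b), $x$ belongs to $Z_{n,\xi^n}$. By (c), we have $W_{N,\xi}=W_{n+1,\xi}$ outside $\Omega_n$, so \eqref{Equ:Omega} gives
\[\int(W_{N,\xi}-W_{n,\xi})\dd\eta_x\leqslant\eps+N\eps\cdot\eps^2\leqslant2\eps.\]
Thus $F_N\geqslant F_n-2\eps+m(N-n)\eps/2$. If $n>0$, then $F_n\geqslant-5\eps$. If $n=0$, then $F_0\geqslant-\delta-\kappa\geqslant-mN\eps/2$. The claim follows in both cases.

Consequently $H_{\varphi_t-W_{N,\xi}}(x)\geqslant-8\eps$ for all $x$ and $t$. Take $u=P_sW_{N,\xi}$ with $s>0$. This function is symmetric and real-analytic, and it inherits the four stated bounds from $W_{N,\xi}$. It tends to $W_{N,\xi}$ uniformly and in $\mathcal D_v$ as $s\to0$, so the last assertion holds for small $s$.
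\end{proof}

\section{Applications}\label{Sec:applications}

We first apply the criterion of Section \ref{Sec:criterion} to construct the metrics. We then describe some consequences.

\subsection{Existence of analytic metrics}

The pair $(\mathscr X,L)$ is as in Section \ref{Sec:reminders}.

\begin{theo}\label{Thm:main}
Let $v$ be an archimedean place of $K$. Suppose that the metric of $\overline L$ is continuous and semipositive at $v$, and positive at the other archimedean places. For every $\kappa_0>0$, there is a symmetric continuous function $f$ on $X_v$ with
\[\|f\|_{\sup}\leqslant\frac4{n_v}\big(h_{\overline L}(X)-\abso(\overline L)\big)+\kappa_0\]
such that the Hermitian line bundle $\overline L'$, obtained by multiplying the metric at $v$ by $e^{-f}$, has the following properties:
\begin{enumerate}[1)]
\item its metric at $v$ is real-analytic and positive;
\item $h_{\overline L'}(x)>h_{\overline L'}(X)$ for every closed point $x$ of $X$;
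\item $\ess(\overline L')=\abso(\overline L')=h_{\overline L'}(X)$.
\end{enumerate}
\end{theo}

\begin{proof}
A projective embedding by a power of $L$ on $X$ provides a symmetric, real-analytic and positive metric at $v$. The given metric is its product by $e^{-D\psi}$, for some continuous function $\psi$. Replace $\psi$ by $(1-s)P_s\psi$, where $P_s$ is the heat operator of this reference metric. We obtain real-analytic positive metrics which converge uniformly to the given one as $s\to0$. Both $h_{\overline L}(X)$ and $\abso(\overline L)$ are continuous under uniform convergence of semipositive metrics. We may therefore assume that we are in the setting of Section \ref{Sec:reminders}.

Choose $\kappa\in(0,1]$ with $10D\kappa\leqslant\kappa_0$, and then $\sigma$ as in \S\ref{SubSec:wells}. Let $k_0$ be a large integer, and let $u$ be given by Proposition \ref{Pro:uniform} for $\eps=\sigma_{k_0}^3/10$. Put $A=16\delta+20\kappa$. Since $\|\varphi_t-u\|_{\sup}\leqslant A/2$, a point with $H_0(x)>A$ satisfies $H_{\varphi_t-u}(x)>0$ for every $t\in2Q$. Let $I$ be the countable set of the remaining closed points, and put
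\[\Phi_x(t)=H_{\varphi_t-u}(x)\qquad(x\in I,\ t\in2Q).\]
Since the $e_j$ are orthonormal, these functions have the form considered in \S\ref{SubSec:cube}. They satisfy condition 1) of Theorem \ref{Thm:criterion} by the choice of $\eps$.

Let us verify condition 2). Fix $k\geqslant k_0$ and $t\in2Q$, and put $\varphi=\varphi_t-u$. Then $\|\varphi\|\leqslant C$ and $\Lambda(\varphi)\leqslant\exp(C\sigma_k^{-6})$, with $C$ independent of $k_0$, $k$ and $t$. Apply Proposition \ref{Pro:pairs} with $\tau=\exp(-\sigma_k^{-13/2})$. Let $c_x$ be the component of $b_x+\varphi$ orthogonal to $e_1,\dots,e_k$. For large $k_0$,
\[\|c_x\|^2\leqslant\|b_x+\varphi\|^2\leqslant C\sigma_k^{-13/2}\leqslant\sigma_k^{-7}.\]
For $j\leqslant k$, compare the two numbers
\begin{align*}
\frac{\partial\Phi_x}{\partial t_j}(t)&=\int e_j\dd(\eta_x-\mu)+\langle\varphi,e_j\rangle,\\
\langle b_x+\varphi,e_j\rangle&=\int P_\tau e_j\dd(\eta_x-\mu)+\langle\varphi,e_j\rangle.
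\end{align*}
Both are $O(k^C)$, and their difference is $O(k^C\sqrt\tau)$. Hence assertion 3) of Proposition \ref{Pro:pairs} gives, for $x\neq y$,
\[\Phi_x(t)+\Phi_y(t)\geqslant\nabla_k\Phi_x(t)\cdot\nabla_k\Phi_y(t)+\langle c_x,c_y\rangle-Ck^C\exp(C\sigma_k^{-6})\sqrt\tau.\]
If $k_0$ is large enough, the error term is at most $\sigma_k^3$ for every $k\geqslant k_0$.

Theorem \ref{Thm:criterion} now provides $t\in Q$ such that $H_{\varphi_t-u}(x)>0$ for all closed points $x$. Take $f=D(\varphi_t-u+4\delta)$. Then $\|f\|_{\sup}\leqslant4D\delta+10D\kappa$, which gives the stated bound. The metric of $\overline L'$ at $v$ is real-analytic, and its curvature is
\[D(\mu+\ddc\varphi_t-\ddc u)\geqslant D\mu/4.\]
This proves 1), and \eqref{Equ:meaning} proves 2). In particular $\abso(\overline L')\geqslant h_{\overline L'}(X)$, so 3) follows from \eqref{Equ:Zhang}.
\end{proof}

\subsection{Consequences}

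\begin{coro}
For each archimedean place $w\neq v$, let $\mu_w$ be a symmetric probability measure on $X_w$ with smooth positive density. There are such a measure $\mu_v$ on $X_v$, with real-analytic density, and positive metrics on $L$ of curvatures $D\mu_w$, with the following property. Sequences $(x_n)$ of distinct closed points with $h_{\overline L}(x_n)\to h_{\overline L}(X)$ exist, and for each of them $\eta_{x_n,w}$ converges weakly to $\mu_w$ at every archimedean place $w$.
\end{coro}

\begin{proof}
Choose metrics of curvature $D\mu_w$ for $w\neq v$ and any positive metric at $v$, and apply Theorem \ref{Thm:main}. The sequences exist by assertion 3). The convergence is the theorem of Szpiro, Ullmo and Zhang \cite{SUZ}, in the form given in \cite[Theorem 3.1]{Yuan}.
\end{proof}

For example, over $\mathbb Q(\sqrt2)$, the Fubini--Study measure on $\mathbb P^1$ and the hyperbolic measure on any curve of genus at least two occur as limit measures in that theorem.

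\begin{coro}
A family of continuous semipositive metrics on $L$ satisfies \eqref{Equ:E} if and only if it is a uniform limit of families of real-analytic positive metrics which satisfy \eqref{Equ:E}.
\end{coro}

\begin{proof}
Both sides of \eqref{Equ:E} are continuous under uniform limits, which gives one implication. Conversely, \eqref{Equ:E} implies $\abso(\overline L)=h_{\overline L}(X)$ by \cite[Theorem 6.6]{Ballay}. Approximate all the metrics by real-analytic positive ones, as at the start of the proof of Theorem \ref{Thm:main}. The difference between the normalized height and the absolute minimum is then arbitrarily small, and so is the function $f$ given by that theorem.
\end{proof}

Thus the Weil height on $\mathbb P^1(\overline{\mathbb Q})$, whose curvature is carried by the unit circle, is a uniform limit of heights to which the original theorem of \cite{SUZ} applies.

\begin{coro}\label{Cor:Mumford}
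If $L$ is relatively ample, it has real-analytic positive metrics such that $\overline L$ has strictly positive degree on every integral curve of $\mathscr X$, while $\overline L\cdot\overline L=0$. No positive power of $L$ then has a nonzero section on $\mathscr X$ whose sup norms are all at most $1$.
\end{coro}

\begin{proof}
Apply Theorem \ref{Thm:main}, starting from real-analytic positive metrics, and scale the metric at $v$ so that $h_{\overline L}(X)=0$. This gives the first assertion. Suppose that $s$ is a nonzero section of $L^{\otimes n}$ with sup norms at most $1$. Its divisor has a horizontal component, so
\[n\,\overline L\cdot\overline L=\widehat{\deg}\big(\overline L|_{\operatorname{div}s}\big)-\sum_wn_w\int\log\|s\|_w\,c_1(\overline L)_w>0,\]
which is a contradiction.
\end{proof}

So on no arithmetic surface can the condition $\overline L\cdot\overline L>0$ be dropped from the arithmetic Nakai--Moishezon criterion \cite{Zhang92}, even for analytic metrics of positive curvature.

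\begin{coro}
Every product of curves over $K$ carries an ample line bundle, with a model and real-analytic metrics of strictly positive curvature, whose essential minimum equals the normalized height of the product.
\end{coro}

\begin{proof}
Take the exterior tensor product of bundles given by Corollary \ref{Cor:Mumford}. The height of a point is the sum of the heights of its coordinates, and a product of infinite subsets of the curves is Zariski dense. Hence the absolute and essential minima both vanish. The normalized height lies between them by \cite[Theorem 1.10]{Zhang95}.
\end{proof}

\begin{rema}
By the comparisons of \cite[\S4.3]{Chen}, the bundles of Theorem \ref{Thm:main} are asymptotically semistable: their asymptotic measure is a Dirac mass. On a curve, this property therefore restricts neither the model nor the positive metrics away from one archimedean place.

In higher dimension we have only treated products of curves. Proposition \ref{Pro:pairs} uses in an essential way that points of a curve are divisors, and we know no substitute for it in general. The first open case is the following: does $\mathcal O(1)$ on $\mathbb P^2_{\mathbb Z}$ admit a smooth metric of strictly positive curvature whose essential minimum equals the normalized height?
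\end{rema}

\begin{thebibliography}{99}

\bibitem{Autissier} P. Autissier, \emph{Points entiers sur les surfaces arithm\'etiques}, J. reine angew. Math. 531 (2001).

\bibitem{Ballay} F. Balla\"y, \emph{Arithmetic Okounkov bodies and positivity of adelic Cartier divisors}, J. Algebraic Geom. 33 (2024).

\bibitem{BS} F. Balla\"y and M. Sombra, \emph{Approximation of adelic divisors and equidistribution of small points}, arXiv:2407.14978.

\bibitem{BPRS} J. I. Burgos Gil, P. Philippon, J. Rivera-Letelier and M. Sombra, \emph{The distribution of Galois orbits of points of small height in toric varieties}, Amer. J. Math. 141 (2019).

\bibitem{Chen} H. Chen, \emph{\'Equidistribution et diff\'erentiabilit\'e}, arXiv preprint, December 2008.

\bibitem{CE} H. Cohn and N. Elkies, \emph{New upper bounds on sphere packings I}, Ann. of Math. 157 (2003).

\bibitem{DM} L. DeMarco and N. M. Mavraki, \emph{Variation of canonical height and equidistribution}, Amer. J. Math. 142 (2020).

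\bibitem{Faltings} G. Faltings, \emph{Calculus on arithmetic surfaces}, Ann. of Math. 119 (1984).

\bibitem{FRL} C. Favre and J. Rivera-Letelier, \emph{\'Equidistribution quantitative des points de petite hauteur sur la droite projective}, Math. Ann. 335 (2006).

\bibitem{Hriljac} P. Hriljac, \emph{Heights and Arakelov's intersection theory}, Amer. J. Math. 107 (1985).

\bibitem{KP} S. Kawaguchi and F. Pazuki, \emph{Absolute minimum of a height associated to a semipositive adelic line bundle}, arXiv:2607.20878.

\bibitem{Lang} S. Lang, \emph{Introduction to Arakelov theory}, Springer, 1988.

\bibitem{Levenshtein} V. I. Levenshtein, \emph{On bounds for packings in $n$-dimensional Euclidean space}, Soviet Math. Dokl. 20 (1979).

\bibitem{Rumely} R. Rumely, \emph{On Bilu's equidistribution theorem}, Contemp. Math. 237 (1999).

\bibitem{Seeley} R. T. Seeley, \emph{Eigenfunction expansions of analytic functions}, Proc. Amer. Math. Soc. 21 (1969).

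\bibitem{SUZ} L. Szpiro, E. Ullmo and S. Zhang, \emph{\'Equir\'epartition des petits points}, Invent. Math. 127 (1997).

\bibitem{Yuan} X. Yuan, \emph{Big line bundles over arithmetic varieties}, Invent. Math. 173 (2008).

\bibitem{Zdunik} A. Zdunik, \emph{Parabolic orbifolds and the dimension of the maximal measure for rational maps}, Invent. Math. 99 (1990).

\bibitem{Zhang92} S. Zhang, \emph{Positive line bundles on arithmetic surfaces}, Ann. of Math. 136 (1992).

\bibitem{Zhang95} S. Zhang, \emph{Small points and adelic metrics}, J. Algebraic Geom. 4 (1995).

\end{thebibliography}

\end{document}
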